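# The Jacquet–Langlands correspondence for curves over a local non-archimedean field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve of genus at least $2$ over a $p$-adic field. Every class $\alpha\in\mathrm{Br}(C)[N]$ defines an inner form of the moduli stack of rank $N$ bundles on $C$, and the same Hecke operators act on half-densities on all these forms. We prove a Jacquet–Langlands correspondence between them. The Hecke spectrum of $\alpha$ embeds into that of $\mathrm{GL}(N)$, with multiplicities and up to explicit signs, and it depends only on the subgroup generated by $\alpha$. For $N=2$ we also prove multiplicity one and show that the image is cut out by local conditions. The same method proves, in characteristic $0$, two conjectures of Kazhdan on Hecke operators for division algebras on $\mathbb P^1$.

## 1. Introduction

**1.1. Half-densities on moduli spaces of twisted bundles.** Let $F$ be a finite extension of $\mathbb Q_p$, let $N\ge2$, and put $G=\mathrm{PGL}(N)$. Except in 1.10, Theorem 1.11 and Section 7, $C$ is a smooth projective geometrically connected curve over $F$ of genus $g\ge 2$, with canonical bundle $K$.

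Let $X\subset\mathrm{Bun}_G$ be the dense open substack of stable bundles without automorphisms. It is a smooth variety. A $G$-bundle has a class $\alpha\in\mathrm{Br}(C)[N]$, and this divides $X(F)$ into open subsets $X_\alpha$. A point of $X_\alpha$ is the projectivization of an $\alpha$-twisted vector bundle $E$ of rank $N$, and the possible $E$ form a torsor under $\mathrm{Pic}(C)$.

For a continuous unitary character $\zeta$ of $\mathrm{Pic}(C)$, let $\mathcal H_{\alpha,\zeta}$ be the space of square-integrable half-densities on $X_\alpha$, twisted so that $f(E\otimes M)=\zeta(M)f(E)$. The class $\alpha=0$ corresponds to $\mathrm{GL}(N)$. The class of a central simple $F$-algebra $L$ of degree $N$ corresponds to $L^*$-bundles.

**1.2. Hecke operators.** A *colored divisor* is a finite sum $D=\sum\lambda_yy$ over closed points, where $\lambda_y=(\lambda_{y,1}\ge\dots\ge\lambda_{y,N})\in\mathbb Z^N$. These form a monoid generated by the $\omega_iy$ and $-\omega_Ny$, where $\omega_i=(1^i,0^{N-i})$. Put
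$$D_{\le i}=\sum_y(\lambda_{y,1}+\dots+\lambda_{y,i})\,y,\qquad \det D=D_{\le N},\qquad D^*=\sum_y(-w_0\lambda_y)\,y.$$
A *$D$-modification* of $E$ is a bundle $E'$ equal to $E$ away from $|D|$, with $E'=z^{\lambda_y}E$ in a suitable basis at each geometric point over $y$. Here $z$ is a local coordinate.

The Hecke operator $h_D$ of [EFK], [BK] integrates over the $D$-modifications; see 2.1. We fix a non-zero cotangent vector at each closed point, so that $h_D$ is scalar-valued. A *Hecke eigenvalue* is a multiplicative function $D\mapsto\eta_D$. It determines $\zeta$, and we denote its eigenspace by $\mathcal H_\alpha(\eta)$.

**Proposition 1.3.** *The $h_D$ are commuting bounded normal operators, and $\mathcal H_{\alpha,\zeta}$ is the Hilbert direct sum of finite-dimensional eigenspaces $\mathcal H_\alpha(\eta)$.*

Statements of this kind are predicted by [EFK, Conjecture 1.2], and are proved in [EFK2] for $\mathrm{PGL}(2)$ on $\mathbb P^1$ with parabolic points. For us this is a preliminary step. We include a proof because we need operators of trace class.

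**1.4. The correspondence.** For bundles on $\mathbb P^1$ trivialized at $0$ and $\infty$, Braverman and Kazhdan attach a Hecke eigenvalue to each square-integrable representation $\pi$ of $G(F)$. For the simplest divisors it is proportional to the character of $\pi$ divided by the formal degree [BK, Theorems 1.9 and 1.12]. The local Jacquet–Langlands correspondence [DKV] preserves this ratio up to sign.

On a general curve there is no character to compare, and no description of the spectrum by Galois data is known [BK-icm, 1.2]. We show that the correspondence nevertheless exists.

For a closed point $y$ put $\chi_\alpha(y)=\exp(2\pi\sqrt{-1}\,\mathrm{inv}(\alpha|_y))$, and let $d_y$ be the order of $\alpha|_y$. We use Lichtenbaum's duality theorem [Li] in the following form. *For every smooth projective geometrically connected curve over $F$, the function $\chi_\alpha$ defines a character of the Picard group, and $\chi_\alpha=1$ only if $\alpha=0$.*

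Let $U_\alpha$ be multiplication by $\chi_\alpha(\det E)$ on $\mathcal H_{0,\zeta}$. Call $\eta$ *$\alpha$-compatible* if $\eta_{\omega_iy}=0$ whenever $d_y\nmid i$. For such $\eta$, define another $\alpha$-compatible eigenvalue by
$$\eta^\sharp_{\omega_iy}=(-1)^{i-i/d_y}\,\eta_{\omega_iy}\qquad(d_y\mid i).$$
Since $h_DU_\alpha=\chi_\alpha(\det D)^{-1}U_\alpha h_D$, the operator $U_\alpha$ permutes the eigenspaces and preserves exactly the $\alpha$-compatible ones. Our main result is the following.

**Theorem 1.5.**

1. *Every eigenvalue occurring in $\mathcal H_{\alpha,\zeta}$ is $\alpha$-compatible, and for every $\alpha$-compatible $\eta$,*
$$\dim\mathcal H_\alpha(\eta)=\mathrm{Tr}\big(U_\alpha,\ \mathcal H_0(\eta^\sharp)\big).$$
*In particular $\dim\mathcal H_\alpha(\eta)\le\dim\mathcal H_0(\eta^\sharp)$, so $\eta\mapsto\eta^\sharp$ embeds the spectrum of $\alpha$ into the spectrum of $\mathrm{GL}(N)$.*
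2. *If $\alpha$ and $\beta$ generate the same subgroup of $\mathrm{Br}(C)$, then $\mathcal H_{\alpha,\zeta}$ and $\mathcal H_{\beta,\zeta}$ are isomorphic as Hecke modules.*

**1.6. An example.** If $\alpha$ comes from an $F$-algebra of invariant $j/N$, then $U_\alpha=\exp(2\pi\sqrt{-1}\,j\deg E/N)$. Let $\mathcal H^e\subset\mathcal H_{0,1}$ be the part supported in degree $e$ modulo $N$. It is a module over the $h_D$ with $N\mid\deg\det D$.

**Corollary 1.7.**

1. *Up to isomorphism, $\mathcal H^e$ depends only on $\gcd(e,N)$.*
2. *If $N$ is an odd prime and $L$ is a central division $F$-algebra of degree $N$, then $\mathcal H^0\simeq\mathcal H^1\oplus\mathcal H_{[L],1}$.*

**1.8. The case of quaternion algebras.** For $N=2$ we obtain the full analog of the theorem of Jacquet and Langlands.

**Theorem 1.9.** *Let $N=2$. Then every $\mathcal H_\alpha(\eta)$ has dimension at most $1$. The map $\eta\mapsto\eta^\sharp$ is a bijection from the spectrum of $\alpha$ onto the $\alpha$-compatible part of the spectrum of $\mathrm{GL}(2)$.*

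**1.10. The case of $\mathbb P^1$.** Let $B$ be a quadratic étale $F$-algebra, and embed $\mathrm{Spec}\,B$ in $\mathbb A^1$. For a central division algebra $L$ of degree $N$, put $G_L=(L\otimes B)^*/F^*$ and $H_L=L^*/F^*$. Then $G_L/H_L$ classifies $L^*$-bundles on $\mathbb P^1$ trivialized along $\mathrm{Spec}\,B$, up to twisting by $\mathcal O(1)$. For split $B$ this is an inner form of the setting of [BK].

Kazhdan [Ka] identifies $H_L\backslash G_L/H_L$ with a space $\Xi$ independent of $L$, and shows that convolution of bi-invariant measures is commutative. For a reduced divisor $A$ disjoint from $\mathrm{Spec}\,B$, the operator $h_{\omega_1A}$ is convolution with a measure $\mu_A^L$ on $\Xi$.

**Theorem 1.11.**

1. *The convolution product of compactly supported measures on $\Xi$ does not depend on $L$.*
2. *The measures $\mu_A^L$ do not depend on $L$.*

These are the two conjectures of [Ka], for fields of characteristic $0$. The first is proved there for split $B$, and for $N\in\{1,2,3,4,6\}$.

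**1.12. Remark.** We compute traces of Hecke operators as integrals over group-valued Hitchin systems. These systems appear in [HM], and are used in [FN] to geometrize the trace formula over finite fields. The idea of comparing $p$-adic volumes of twisted Hitchin fibers by arithmetic duality is due to Groechenig, Wyss and Ziegler [GWZ]. Corollary 1.7(1) is a spectral analog of their theorem on independence of the degree. The proof of Theorem 1.9 uses Whittaker coefficients in the geometric form of Drinfeld [Dr].

We have not proved multiplicity one for $N>2$. By Theorem 1.5, the following statement would extend Theorem 1.9 to all $N$.

**Conjecture 1.13.** *For all $N$ and $\eta$ one has $\dim\mathcal H_0(\eta)\le1$.*

## 2. Digression on Hecke correspondences

**2.1. The Hecke measure.** Let $\mathcal Z_D$ be the stack of $D$-modifications $(E,E')$, taken up to twisting. Its projections $p,p'$ to $\mathrm{Bun}_G$ are smooth, with geometrically irreducible fibers. Let $\mathcal V,\mathcal V'$ be the bundles of traceless endomorphisms of $E,E'$, and put $\mathcal K=\mathcal V\cap\mathcal V'$. The trace form identifies $\mathcal K^\vee$ with $\mathcal V+\mathcal V'$.

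The tangent complex of $\mathcal Z_D$ is $R\Gamma(\mathcal K)[1]$. The relative tangent spaces of $p,p'$ are $R=\Gamma(\mathcal V/\mathcal K)$ and $R'=\Gamma(\mathcal V'/\mathcal K)$. If $\nu$ is a $1$-form invertible near $|D|$, then $\sum\mathrm{Res}\,\mathrm{Tr}(vv')\nu$ is a perfect pairing between $R$ and $R'$. Its determinant gives
$$\omega_{\mathcal Z_D}^{\otimes2}\simeq p^*\omega_{\mathrm{Bun}_G}\otimes p'^*\omega_{\mathrm{Bun}_G}.\tag{2.1}$$
This is the isomorphism of [EFK, Theorem 1.1], in the form used in [BK, Section 6]. It depends only on the values of $\nu$ on $|D|$, and changing these values multiplies it by a constant. By definition,
$$\langle h_Df,f'\rangle=\int_{\mathcal Z_D(F)}f(E')\overline{f'(E)}.$$

The stack $\mathcal Z_{D_1+D_2}$ is open and dense in $\mathcal Z_{D_1}\times_{\mathrm{Bun}_G}\mathcal Z_{D_2}$. On it, the sheaf $\mathcal K$ of the composite lies in that of each factor, and the isomorphisms (2.1) are compatible up to sign. By homogeneity both facts can be checked on diagonal modifications with $\nu=dz$, where the residue pairings are permutation matrices.

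For $\zeta=1$, the operators $h_D$ act on half-densities with values in $[0,\infty]$. There $h_{D_1+D_2}=h_{D_1}h_{D_2}$, and $h_{D^*}$ is the adjoint of $h_D$. For general $\zeta$ we have $|h_Df|\le h_D|f|$.

Call a geometric point of $\mathcal Z_D$ *free* if $H^1(\mathcal K^\vee(-2x))=0$ for all $x\in C(\overline F)$. This is an open condition. It implies $H^1(\mathcal K^\vee)=0$, which says that $(p,p')$ is smooth at that point.

**Lemma 2.2.** *Fix $E$, a closed point $y$, and $0<i<N$. There is $k$ such that $E$ has a free $D$-modification over $\overline F$ whenever $D-k\omega_iy$ is a colored divisor.*

*Proof.* Choose a geometric point over $y$. In the completion of $E$ there, let $U$ be a direct summand of rank $N-i$ which is the graph of a matrix whose entries are algebraically independent over $\overline F(C)$. A rational endomorphism of $E$ preserving $U[z^{-1}]$ is scalar.

Let $\mathcal K_k$ be the sheaf attached to the modification $U+z^kE$. The pairs $(x,[v])$ with $0\ne v\in H^0(\mathcal K_k\otimes K(2x))$ form a decreasing sequence of projective varieties. Their intersection is empty, so one of them is empty. By Serre duality the corresponding modification is free. Extending it to a $D$-modification only decreases $\mathcal K$. ∎

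Call $D$ *large* if free points are dense in $\mathcal Z_D$. Applying the lemma in each component of $\mathrm{Bun}_G$, we see that for $k\gg0$ all divisors $k\omega_iy+D'$ are large.

**2.3. Colliding points.** Let $\mathcal Q^d$ be the stack of inclusions $E'\subset E$ of colength $d$, up to twisting. Both projections to $\mathrm{Bun}_G$ are smooth and proper. The fiber of $\mathcal Q^d\to C^{(d)}$ over a reduced divisor $A$ is $\mathcal Z_{\omega_1A}$.

Where $E/E'$ is a cyclic module, both maps to $\mathrm{Bun}_G\times C^{(d)}$ are smooth with relative tangent spaces $R,R'$, and the residue pairing is perfect. The complement of this locus has codimension at least $2$. Hence, locally on $C^{(d)}$, a choice of $\nu$ and of a volume form $dA$ gives an isomorphism (2.1) on all of $\mathcal Q^d$.

The density $f(E')\overline{f'(E)}$ then pushes forward to $\langle h_{\omega_1A}f,f'\rangle|dA|$. Whenever $A$ varies, we normalize $h_{\omega_1A}$ by such a $\nu$.

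## 3. The trace formula

**3.1. Fixed points.** Let $D=D_1+D_2$ with both $D_j$ large. Let $Z_j\subset\mathcal Z_{D_j}$ be the free locus over $X\times X$. Integration along the smooth map $Z_j\to X\times X$ gives the kernel of $h_{D_j}$.

Let $Y\subset Z_1\times_XZ_2$ be the locus where the first and last $G$-bundles coincide. It is smooth, and (2.1) gives a trivialization $\Omega^2$ of $\omega_Y^{\otimes 2}$. A point of $Y(F)$ is a chain of modifications $E,E_1,E'$ admitting an isomorphism $\varphi:E'\simeq E\otimes M$. The class $M\in\mathrm{Pic}(C)$ is unique, and $\varphi$ is unique up to a scalar.

Suppose that $h_{D_1}$ and $h_{D_2}$ are Hilbert–Schmidt on $L^2(X(F))$. Integrating the product of their kernels gives, for bounded $w$,
$$\mathrm{Tr}(h_Dw,\ \mathcal H_{\alpha,\zeta})=\int_{Y(F),\ E\in X_\alpha}\zeta(M)\,w(E)\,|\Omega|.\tag{3.1}$$
If $D_2=D_1^*$, then without any assumption $\|h_{D_1}\|_{HS}^2=\mathrm{vol}\,Y(F)$ in $[0,\infty]$.

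The determinant $a_N=\det\varphi$ trivializes $M^N(\det D)$. There are finitely many isomorphism classes of pairs $\tau=(M,a_N)$, since $H^1(C,\mu_N)$ is finite. Let $Y_\tau$ classify points of $Y$ together with a $\varphi$ of determinant $a_N$. It is étale over $Y$, and each point of $Y(F)$ has $|\mu_N(F)|$ preimages in $\bigsqcup_\tau Y_\tau(F)$.

**3.2. Spectral curves.** Regard $\varphi$ as a rational section of $\mathcal End(E)\otimes M$. Put
$$\mathcal C=\bigoplus_{0<i<N}M^i(D_{\le i}),\qquad \mathcal A_\tau=H^0(C,\mathcal C).$$
The traces $a_i=\mathrm{Tr}\,\Lambda^i\varphi$ define a map $a:Y_\tau\to\mathcal A_\tau$. Write $P_a(\xi)=\sum_{i=0}^N(-1)^ia_i\xi^{N-i}$. Call $a$ *generic* if:

(a) the curve $P_a(\xi)=0$ is smooth over $C\setminus|D|$;

(b) at each geometric point of $|D|$, with coweight $\lambda$, the roots of $P_a$ lie in $\overline F((z))$ and have pairwise distinct leading terms $c_jz^{-\lambda_j}$.

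By the theory of Newton polygons, (b) is an open condition on the value of $a$ in the fiber of $\mathcal C$.

**Lemma 3.3.** *The locus where $a$ is generic is dense in $Y_\tau$.*

*Proof.* Work over $\overline F$ and fix $E,E_1$. Then $\varphi=u_2u_1$, where $u_1:E\dashrightarrow E_1$ and $u_2:E_1\dashrightarrow E\otimes M$ vary independently with fixed determinants. The tangent space at $u_j$ is $H^0(\mathcal K_j^\vee)$. By freeness it surjects onto $\mathcal K_j^\vee|_{2x}$ for all $x$.

For $x\notin|D|$, the $1$-jet of $\varphi$ at $x$ therefore defines a smooth map to the space of jets with given determinant. The jets whose spectral curve is singular over $x$ have codimension at least $2$. Indeed, $\varphi(x)$ must have a multiple eigenvalue $\xi\ne0$. Non-regular matrices have codimension $3$, and for regular $\varphi(x)$ the equation $\partial_zP_a(\xi)=0$ is a non-trivial condition on the derivative. Letting $x$ vary, we get (a) on a dense set.

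For $x\in|D|$, consider $u_j$ modulo the first congruence subgroups on both sides. It lies in a homogeneous space of $\mathrm{SL}(N)\times\mathrm{SL}(N)$ with tangent space $\mathcal K_j^\vee|_x$. So $(u_1,u_2)$ maps smoothly to the product of these two irreducible varieties. The value $a(x)$ is a regular function on this product, and (b) holds for suitable diagonal matrices. ∎

**3.4. The fibers.** Let $\mathcal A_\tau^\circ$ be the set of generic points in the image of $Y_\tau$. For such $a$, let $\pi:\Sigma_a\to C$ be the smooth projective model of the spectral curve.

Under (b), $\Lambda^i\varphi$ has a pole of order exactly $\lambda_1+\dots+\lambda_i$, so $(E,E')\in\mathcal Z_D$. Moreover the completion of $E$ has a basis of eigenvectors of $\varphi$. To see this, split off the summand on which $z^{\lambda_1}\varphi$ is invertible and use induction.

Together with the usual spectral correspondence [BNR] over $C\setminus|D|$, this shows that the pairs $(E,\varphi)$ over $a$ are the direct images of line bundles on $\Sigma_a$. The same holds for twisted bundles. Since some direct image lies in $X$, the curve $\Sigma_a$ is geometrically connected and $\pi^*$ is injective on Picard schemes.

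Thus the generic locus of $Y_\tau$ is open in the family $\mathcal P_\tau\to\mathcal A_\tau^\circ$ with fibers
$$\mathcal P_a=\mathbf{Pic}_{\Sigma_a}/\mathbf{Pic}_C.$$
It is also dense. Indeed, $\mathcal P_\tau$ has $N$ geometrically irreducible components, indexed by the degree. The space $Y_\tau$ meets every degree, because the two correspondences dominate the products of the irreducible moduli stacks of bundles with fixed determinants.

The points of $\mathcal P_a(F)$ of Brauer class $\alpha$ form the set $\mathcal P_{a,\alpha}$ of $\pi^*\alpha$-twisted line bundles modulo $\mathrm{Pic}(C)$. It is empty if $\pi^*\alpha\neq0$. Otherwise it is a coset of the compact open subgroup $\mathcal P_{a,0}=\mathrm{Pic}(\Sigma_a)/\mathrm{Pic}(C)$.

Let $\mathcal J$ be the traceless part of $\pi_*\mathcal O$, and put $\gamma=\mathrm{Ad}\,\varphi:\mathcal V'\simeq\mathcal V$. The sequence
$$0\to\mathcal J\to\mathcal K\xrightarrow{1-\gamma}\mathcal V\to\mathcal J^\vee\to0\tag{3.2}$$
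is exact, and $v\mapsto\frac d{dt}a((1+tv)\varphi)|_{t=0}$ induces an isomorphism $\mathcal J^\vee\simeq\mathcal C$. Away from $|D|$ both statements hold because $\varphi$ is regular. On $|D|$ they follow from (b), using a basis of eigenvectors.

The tangent space of $Y_\tau$ is $\mathbb H^1(\mathcal K\to\mathcal V)$. So (3.2) gives
$$0\to H^1(\mathcal C^\vee)\to TY_\tau\to H^0(\mathcal C)\to0,$$
which is the tangent sequence of the map $a$. Its outer terms are constant vector spaces. Choosing volume forms on them defines a top form $\Omega_\tau$ on $\mathcal P_\tau$. It is the product of $da$ and a translation-invariant form on the fibers.

**Proposition 3.5.** *The ratio $|\Omega|/|\Omega_\tau|$ is a constant, the same on all components of $\mathcal P_\tau$.*

*Proof.* Write $\mathsf d(\mathcal W)=\det R\Gamma(C,\mathcal W)$ and ignore signs. Take for $\nu$ a regular $1$-form whose divisor $S$ is reduced and misses $|D|$.

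We have $\det TY=\mathsf d(\mathcal V)/\mathsf d(\mathcal K)$. The form $\Omega_\tau$ comes from the identification, by (3.2), of this line with the constant line $\ell=\mathsf d(\mathcal C)/\mathsf d(\mathcal C^\vee)$. The same line equals $\det R$ via the inclusion of $\mathcal K$, and equals $\det R'=\mathsf d(\mathcal K^\vee)/\mathsf d(\mathcal V)$ via $\gamma$. The form $\Omega^2$ is the residue pairing of these two copies.

The dual of (3.2) has middle arrow $1-\gamma^{-1}:\mathcal V\to\mathcal K^\vee$, and it gives another identification $\det R'\simeq\ell$. This agrees with the previous one. Indeed, $\gamma:\mathcal K\to\mathcal V$ and $-1:\mathcal V\to\mathcal K^\vee$ define a map from (3.2) to its dual. It is $\pm1$ on the outer terms, and its cokernel is the isomorphism $-\gamma^{-1}:\mathcal V/\gamma\mathcal K\to\mathcal V'/\mathcal K$.

For any vector bundle $\mathcal W$, Serre duality and multiplication by $\nu$ give
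$$\sigma_{\mathcal W}:\ \mathsf d(\mathcal W^\vee)/\mathsf d(\mathcal W)\simeq\mathsf d(\mathcal W\otimes K)/\mathsf d(\mathcal W)\simeq\det\Gamma(\mathcal W\otimes K|_S).$$
This is multiplicative in exact sequences. Since $\mathcal K|_S=\mathcal V|_S$, the quotient $\sigma_{\mathcal K}/\sigma_{\mathcal V}$ trivializes $\det R\otimes\det R'$. By the description of Serre duality through residues, it is $\Omega^2$.

Applying multiplicativity to (3.2), we get
$$\Omega^2=(\sigma_{\mathcal C^\vee}/\sigma_{\mathcal C})\cdot\prod_{x\in S}\kappa_x,$$
where $\kappa_x$ is the determinant of the fiber of (3.2) at $x$. The first factor is constant. The factor $\kappa_x$ is an invertible function of $\varphi(x)$, defined on all regular matrices with the given determinant. It extends across the non-regular ones, which have codimension $3$. It is therefore constant, because $\mathrm{SL}(N)$ has no non-constant invertible functions. ∎

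Combining this with (3.1) gives the following formula.

**Theorem 3.6.** *Suppose that $D_1,D_2$ are large and that $h_{D_1},h_{D_2}$ are Hilbert–Schmidt on $L^2(X(F))$. Then*
$$\mathrm{Tr}(h_Dw,\ \mathcal H_{\alpha,\zeta})=\sum_\tau\zeta(M)\int_{\mathcal A_\tau^\circ(F)}\int_{\mathcal P_{a,\alpha}}w(\pi_*\mathcal L)\,d\mathcal L\,da,$$
*where $d\mathcal L$ is a Haar measure on $\mathcal P_a(F)$. The measures do not depend on $\alpha$, $\zeta$ or $w$.*

## 4. Proof of Proposition 1.3

Fix $y$ and $0<i<N$. Take $D_1=k\omega_iy$ and $D_2=D_1^*$.

**Proposition 4.1.** *For $k\gg0$, every $\Omega_\tau$ is regular on a smooth compactification of $\mathcal P_\tau$.*

Here $\det D=0$, so $a_N$ trivializes $M^N$. Put $\mathcal M=\bigoplus_{0<j<N}M^j$. Then $\mathcal C\supset\mathcal M(ky)$, with equality away from $y$. We work over $\overline F$ and write $\mathcal A=\mathcal A_\tau$.

**4.2. Valuations.** Let $|\cdot|$ be a divisorial valuation of a function field over $\overline F$. Call a derivation *logarithmic* if $|\partial f|\le|f|$ for all $f$. In coordinates $s,t_2,t_3,\dots$ in which the divisor is $s=0$, such derivations form a lattice with basis $s\partial_s,\partial_{t_j}$. Let $\|\Omega\|$ be the norm of the value of a top form on a basis. The form is regular along the divisor if and only if $\|\Omega\|<1$.

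In characteristic $0$ this norm is unchanged by finite extensions. If the valuation is non-trivial on a subfield $\mathbb K\supset\overline F$, it is divisorial there. A logarithmic basis is then obtained by lifting one for $\mathbb K$ and adding $\mathbb K$-linear derivations.

Apply this to a component of $\mathcal P_\tau$, with $\mathbb K=\overline F(\mathcal A)$. If the valuation is trivial on $\mathbb K$, then $\|\Omega_\tau\|<1$, since invariant forms on the smooth proper generic fiber are regular. So assume it is non-trivial on $\mathbb K$.

Let $a\in\mathcal A\otimes\mathbb K$ be the generic point. Let $\Lambda\subset\mathcal A\otimes\mathbb K$ be the lattice of all $\partial a$ with $\partial$ logarithmic. For $b\in\mathcal A\otimes\mathbb K$, let $|b|$ be the maximum norm of its coordinates in an $\overline F$-basis.

Pass to a finite extension $\mathbb L$ over which the generic point of our component is the class of a divisor $\sum n_lQ_l$ with $Q_l\in\Sigma_a(\mathbb L)$. An element $\beta\in H^0(\mathcal C\otimes K)\otimes\mathbb K$ defines a regular $1$-form $\theta(\beta)$ on $\Sigma_a$, through $\mathcal C\simeq\mathcal J^\vee$. By the Abel–Jacobi description, the corresponding invariant form on $\mathcal P_a$ is $\pm\sum n_lQ_l^*\theta(\beta)$. Put
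$$\|\beta\|=\max_{l,\delta}\big|\langle Q_l^*\theta(\beta),\delta\rangle\big|,$$
where $\delta$ runs over the $\mathbb K$-linear logarithmic derivations of $\mathbb L$. For every basis $(\beta_j)$ we then have
$$\|\Omega_\tau\|\le\frac{|\det\Lambda|}{|\det(\beta_j)|}\prod_j\|\beta_j\|,\tag{4.1}$$
with determinants taken in $\overline F$-bases.

**Lemma 4.3.** *Let $\nu\in H^0(K)$ and $b\in\Lambda$. Then $\|\nu b\|\le1$. If $b\in H^0(\mathcal M(jy))\otimes\mathbb K$ with $j\ge0$, then $\|\nu b\|^{N+j}\le|b|$.*

*Proof.* Fix $Q_l$ and $\delta$. Points algebraic over $\mathbb K$ contribute zero, so we may assume that $Q_l$ embeds $\mathbb K(\Sigma_a)$ in $\mathbb L$. The pair $(M,a_N)$ is trivial on an étale cover of $C$. After enlarging $\mathbb L$, we may therefore regard the $a_m$ and all roots $\xi_m$ of $P_a$ as elements of $\mathbb L$, with $a_N=1$. Let $\xi$ be the root given by $Q_l$.

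Write $b=\partial a$. Then $\theta(\nu b)=(\partial_0\xi/\xi)\nu$, where $\partial_0$ extends $\partial$ and kills $\overline F(C)$. Lift $\partial$ to a logarithmic derivation $\tilde\partial$ of $\mathbb L$, and put
$$\partial_1=\nu(\delta)\tilde\partial-\nu(\tilde\partial)\delta.$$
This derivation kills $\overline F(C)$, so it equals $\nu(\delta)\partial_0$ on $\mathbb K(\Sigma_a)$. The number to be estimated is therefore $\rho=|\partial_1\xi/\xi|$.

Put $r=|z|$ if the valuation is centered at a point over $y$ with coordinate $z$, and $r=1$ otherwise. Since $\nu$ is regular, $|\partial_1f|\le r|f|$ for all $f$. Hence $\rho\le r\le 1$.

Under the second hypothesis, $|\partial_1a_m|\le\varepsilon:=|b|r^{-j}$ for all $m$. Consider the homomorphism $f\mapsto f(t)=\exp(t\partial_1)f$ into bounded power series, with the multiplicative supremum norm. The series $\xi(t)$ is a root of the polynomial with coefficients $a_m(t)$, and $|a_m(t)-a_m|\le\varepsilon$. Thus
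$$|P_a(\xi(t))|\le\varepsilon\max(1,|\xi|^N).$$
On the other hand,
$$|\xi(t)-\xi_m|=\max(|\xi-\xi_m|,|\partial_1\xi|)\ge\rho\max(|\xi|,|\xi_m|).$$
Since $\prod\xi_m=1$, multiplying over $m$ gives $|P_a(\xi(t))|\ge\rho^N\max(1,|\xi|^N)$. So $\rho^N\le|b|r^{-j}$, and $\rho\le r$ finishes the proof. ∎

**4.4. Proof of Proposition 4.1.** By the theory of elementary divisors, $\Lambda$ has a basis $e_1,e_2,\dots$ with $|e_1|\ge|e_2|\ge\cdots$ whose leading terms form a basis of $\mathcal A$ over the residue field. Let $\Phi_m$ be the span of the first $m$ leading terms.

Consider reduced canonical divisors $S$ disjoint from $y$. The space $\Gamma(\mathcal C|_S)$ has dimension $n=(N-1)(2g-2)$, and $\mathcal A$ maps onto it when $k>4g-4$. Let $m$ be minimal such that $\Phi_m$ maps onto it for some $S$, and put $\epsilon=|e_m|$.

Take $S=\mathrm{div}\,\nu$ general, so that this holds and the leading term of $e_1$ does not vanish on $S$. Choose $c_1=e_1,c_2,\dots,c_n$ among $e_1,\dots,e_m$ whose leading terms restrict to a basis. Let $\nu'\in H^0(K)$ be invertible on $S$.

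For any basis $(b_j)$ of $\Lambda$, the vectors $\nu b_j$ and $\nu'c_l$ form a basis of $H^0(\mathcal C\otimes K)\otimes\mathbb K$. Its determinant has norm $|\det\Lambda|\prod|c_l|$. By (4.1) and Lemma 4.3,
$$\|\Omega_\tau\|\le|e_1|^{-1}\epsilon^{1-n}\prod_j\|\nu b_j\|.\tag{4.2}$$

*The case $\epsilon\ge1$.* If $|e_1|>1$, we are done. Otherwise $|s\partial_sa|\le1$, where $s$ is a uniformizer of $\mathbb K$. This forces $|a|\le1$, and hence $|s\partial_sa|<1$. Take $b_1=s\partial_sa$. Then $\|\nu b_1\|<1$ by Lemma 4.3, and (4.2) gives $\|\Omega_\tau\|<1$.

*The case $\epsilon<1$.* Put $j_l=(l+1)(2g-2)+1$. Choose $l_0$ with $\sum_{l=1}^{l_0}(N+j_l)^{-1}>n$, and assume $k\ge j_{l_0}$. This bound depends only on $N$ and $g$.

For $l\le l_0$, the space $\mathcal A_l=H^0(\mathcal M(j_ly))$ surjects onto the sections of $\mathcal C$ over any $l$ disjoint divisors $S$. By minimality of $m$, the image of $\Phi_{m-1}$ over each of them is a proper subspace. So $\Phi_{m-1}$ meets $\mathcal A_l$ in codimension at least $l$.

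The direct summand $\Lambda\cap(\mathcal A_l\otimes\mathbb K)$ of $\Lambda$ has a basis with independent leading terms. A vector of $\Lambda$ of norm greater than $\epsilon$ has its leading term in $\Phi_{m-1}$. Hence at least $l$ vectors of this basis have norm at most $\epsilon$.

We can therefore choose successively $b_l\in\Lambda\cap(\mathcal A_l\otimes\mathbb K)$, for $l\le l_0$, of norm at most $\epsilon$ and independent in $\Lambda/s\Lambda$. Complete them to a basis of $\Lambda$. Then (4.2) and Lemma 4.3 give
$$\|\Omega_\tau\|\le\epsilon^{-n+\sum_l(N+j_l)^{-1}}<1.\qquad∎$$

**4.5. Boundedness.** A regular top form on a smooth projective variety has finite volume. By 3.1, the operator $T=h_{\omega_iy}$ thus has Hilbert–Schmidt powers $T^k$ for $k\gg0$. For $f\ge0$, commutativity gives
$$\|T^jf\|^2=\langle T^{*j}T^jf,f\rangle\le\|T^{*j}T^jf\|\,\|f\|=\|T^{2j}f\|\,\|f\|.$$
Descending from a large power of $2$, we see that $T$ is bounded. Hence all $h_D$ are bounded, commuting and normal on every $\mathcal H_{\alpha,\zeta}$. The operator $T$ is compact, being normal with a compact power.

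It remains to show that these compact operators have no common kernel. The next argument is modeled on the use of Hecke correspondences as smooth covers in [BK, Section 5].

**Lemma 4.6.** *Let $V\to\mathrm{Bun}_G$ be a smooth map from a variety. For $f\in\mathcal H_{\alpha,\zeta}$, the pullback of $|f|$ is locally integrable on $V(F)$.*

*Proof.* Let $E$ be the bundle at a point of $V(F)$. Choose $y$ at which its Brauer class vanishes, and put $D=k\omega_1y$ with $k\gg0$. By Lemma 2.2, the generic $D$-modification of $E$ lies in $X$. The variety of modifications is rational, so such a modification exists over $F$.

On the variety $Z=p'^{-1}(X)$ the pullback $p^*|f|$ is locally integrable, because $\langle h_D\phi,|f|\rangle<\infty$ for every test half-density $\phi\ge0$. Now $V\times_{\mathrm{Bun}_G}Z$ is smooth over both $Z$ and $V$, and has an $F$-point over the given point. ∎

**Lemma 4.7.** *Let $x$ be a closed point with $\alpha|_x=0$, and put $d=N\deg x$. Suppose that $f\in\mathcal H_{\alpha,\zeta}$ is killed by $h_{\omega_1A}$ for almost all $A$ in a neighborhood $\mathcal U$ of $Nx$ in $C^{(d)}(F)$. Then $f=0$.*

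*Proof.* Take $\mathcal U$ small, compact and open. The class $\alpha$ is trivial on the henselization at $x$. So a local coordinate identifies torsion sheaves with divisor in $\mathcal U$, equipped with an $F(x)$-basis, with an invariant neighborhood of $0$ in $\mathfrak g=\mathfrak{gl}(N,F(x))$.

Let $\phi\in\mathcal H_{\alpha,\zeta}$ be locally constant with small compact support. Let $Q\subset\mathcal Q^d(F)$ be the compact open set lying over $\mathrm{supp}\,\phi$ and $\mathcal U$. Let $\tilde Q\to Q$ be the torsor of bases of $E/E'$, and choose on it a compactly supported smooth relative density with fiber integrals $1$. Multiply this by $f(E')\overline{\phi(E)}$ and push forward to a density $\Psi$ on $\mathfrak g$.

The map $(E',E/E'):\tilde Q\to\mathrm{Bun}_G\times\mathfrak g$ is smooth, because extensions of sheaves on a curve are unobstructed. By 2.3 and Lemma 4.6, $\Psi$ is therefore locally constant with compact support, and its values are the integrals over the fibers.

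By hypothesis, the regular semisimple orbital integrals of $\Psi$ vanish. Such a function is killed by every invariant distribution [HC, Theorem 3.1], so $\Psi(0)=0$. Over $0$ we have $E'=E(-x)$. Hence $\Psi(0)=\zeta(\mathcal O(-x))\int uf\bar\phi$, where $u$ is positive, locally constant and independent of $\phi$. Varying $\phi$ gives $f=0$. ∎

Proposition 1.3 now follows from the spectral theorem. We also see that every eigenvalue which occurs has $\eta_{\omega_1y}\ne0$ for some $y$.

## 5. Proof of Theorem 1.5

**5.1. Comparison of traces.** Fix $y$ and put $D_0=k\omega_1y$ with $k\gg0$. Theorem 3.6 applies to $D=2D_0+D'$ for every colored divisor $D'$.

By 3.4, the volume of $\mathcal P_{a,\alpha}$ equals that of $\mathcal P_{a,0}$ if $\pi^*\alpha=0$, and is zero otherwise. So if $\alpha$ and $\beta$ generate the same subgroup, then
$$\mathrm{Tr}(h_D,\mathcal H_{\alpha,\zeta})=\mathrm{Tr}(h_D,\mathcal H_{\beta,\zeta}).\tag{5.1}$$

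Next, $\chi_{\pi^*\alpha}=\chi_\alpha\circ\mathrm{Nm}$. By Lichtenbaum's theorem for $\Sigma_a$, this character of $\mathcal P_{a,0}$ is trivial exactly when $\pi^*\alpha=0$. Hence
$$\mathrm{vol}\,\mathcal P_{a,\alpha}=\int_{\mathcal P_{a,0}}\chi_\alpha(\mathrm{Nm}\,\mathcal L)\,d\mathcal L.$$
Since $\det\pi_*\mathcal O=\det\mathcal J=(\det\mathcal C)^{-1}$, we have
$$\mathrm{Nm}\,\mathcal L=\det\pi_*\mathcal L\otimes M^{N(N-1)/2}\Big(\sum_{0<j<N}D_{\le j}\Big).$$
Put $\epsilon_\alpha(D)=\chi_\alpha(\sum_{0<j<N}D_{\le j})$ and $\zeta'=\zeta\chi_\alpha^{N(N-1)/2}$. Theorem 3.6 now gives
$$\mathrm{Tr}(h_D,\mathcal H_{\alpha,\zeta})=\epsilon_\alpha(D)\,\mathrm{Tr}(h_DU_\alpha,\mathcal H_{0,\zeta'}).\tag{5.2}$$

**5.2. Comparison of spectra.** Only $\alpha$-compatible eigenspaces contribute to the right side of (5.2). The function $\epsilon_\alpha$ is multiplicative, and for $d_x\mid i$,
$$\epsilon_\alpha(\omega_ix)=\chi_\alpha(x)^{i(i-1)/2+i(N-i)}=(-1)^{i-i/d_x}.$$
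Put $c(\eta)=\dim\mathcal H_\alpha(\eta)-\mathrm{Tr}(U_\alpha,\mathcal H_0(\eta^\sharp))$, omitting the second term if $\eta$ is not compatible. Then (5.2) says that
$$\sum_\eta c(\eta)\,\eta_{D_0}^2\,\eta_{D'}=0\quad\text{for all }D',$$
where $\eta$ runs over eigenvalues with central character $\zeta$. The sum converges absolutely.

The eigenvalues occurring in it lie in a product of closed discs. They satisfy $\overline{\eta_{D'}}=\eta_{D'^*}$. For those coming from the right side, this uses $\epsilon_\alpha(\omega_ix+(\omega_ix)^*)=\chi_\alpha(x)^{i(N-i)}=1$ when $d_x\mid i$.

By the Stone–Weierstrass theorem, the finite measure $\sum c(\eta)\eta_{D_0}^2\delta_\eta$ vanishes. Each $\eta$ has $\eta_{D_0}\ne0$ for a suitable $y$, so $c(\eta)=0$. This proves (1). The same argument applied to (5.1) proves (2). ∎

**5.3. Proof of Corollary 1.7.** Fix a character of the smaller algebra, and let $m_e$ be its multiplicity in $\mathcal H^e$. It is finite, since some compact operator $h_{N\omega_1y}$ acts by a non-zero scalar.

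Let $\alpha$ be the constant class of invariant $1/N$. The trace of $U_{j\alpha}$ on the total eigenspace is $\sum_em_e\exp(2\pi\sqrt{-1}\,je/N)$. By the two parts of Theorem 1.5, it depends only on $\gcd(j,N)$. Fourier inversion gives (1).

If $N$ is an odd prime, then $\eta^\sharp=\eta$, and for $j\ne0$ this trace equals $m_0-m_1$. By Theorem 1.5(1) it is also the multiplicity in $\mathcal H_{j\alpha,1}$. This gives (2). ∎

## 6. Proof of Theorem 1.9

Let $N=2$. It suffices to prove $\dim\mathcal H_0(\eta)\le1$. Indeed, $U_\alpha$ then acts on each non-zero compatible eigenspace by $\pm1$, and Theorem 1.5 shows that this sign is the dimension of the corresponding eigenspace for $\alpha$.

**6.1. Whittaker coefficients.** Assume $\mathcal H_0(\eta)\ne0$. By 2.3 and Lemma 4.6, the function $\eta(A):=\eta_{\omega_1A}$ is locally integrable on each $C^{(d)}(F)$.

For $d>4g-4$, choose locally on $\mathrm{Pic}^d(C)$ an analytic family of line bundles $\mathcal L$. Let $V_d$ be the vector bundle with fibers $H^0(\mathcal L)$. Its dual $V_d^*$ parametrizes extensions
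$$0\to K\otimes\mathcal L^{-1}\to E\to\mathcal O\to0.$$
It is smooth over $\mathrm{Bun}_G$, since $H^1(\mathcal L\otimes K^{-1})=0$.

The canonical line of $\mathrm{Bun}_G$ at $E$ is $\mathsf d(K\mathcal L^{-1})\,\mathsf d(\mathcal O)\,\mathsf d(\mathcal LK^{-1})$, which depends only on $\mathcal L$. After trivializing it, each $f\in\mathcal H_0(\eta)$ gives a locally integrable function $f_d$ on $V_d^*$.

Scaling the extension class by $t$ does not change $E$, and acts on the canonical line by $t^{\pm2(d-2g+2)}$. So $f_d$ is homogeneous of non-zero degree along the fibers. Let $W_d$ be its fiberwise Fourier transform, a generalized function on $V_d$.

**Lemma 6.2.** *On the set of pairs $(s,s')\in V_d\times V_{d'}$ of non-zero sections without common zeros,*
$$W_{d+d'}(ss')=u(s,s')\,\eta(\mathrm{div}\,s')\,W_d(s),$$
*where $u$ is positive, locally constant and independent of $f$.*

*Proof.* Multiplication is a submersion on this set, so the left side is defined. For $s'\in H^0(\mathcal L')$, write $e''\mapsto s'e''$ for the map $H^0(\mathcal L\mathcal L')^*\to H^0(\mathcal L)^*$. It is the pushout of extensions.

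Its fiber over $e$ parametrizes subsheaves of $E_e$ with divisor $A=\mathrm{div}\,s'$. For reduced $A$, it is a dense open set of $\omega_1A$-modifications. The triples $(\mathcal L,s',e'')$ form an $F^*$-torsor over an open subset of $V_d^*\times_{\mathrm{Bun}_G}\mathcal Q^{d'}$, and the latter is proper over $V_d^*$.

Invertible functions on an affine space are constant. Hence the density of 2.3 is a Haar measure in $e''$ times a smooth positive density in $(\mathcal L,s')$. This has two consequences.

First, by Lemma 4.6, $f_{d+d'}(e'')$ is integrable over any set on which $(\mathcal L,s',s'e'')$ stays in a compact set with $s'\neq0$. Second, the eigenvalue equation becomes
$$\int_{s'e''=e}f_{d+d'}(e'')=u(\mathcal L,s')\,\eta(A)\,f_d(e)\quad\text{almost everywhere}.$$

Now pair $W_{d+d'}(ss')$ with a test density $\Phi$. The result is $\int f_{d+d'}(e'')\hat\Phi(s'e'',s')$, where $\hat\Phi$ is the Fourier transform in $s$. Since $\hat\Phi$ has compact support, this integral converges absolutely. Fubini's theorem gives the formula. ∎

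**6.3. End of the proof.** Exchanging $s$ and $s'$ in the lemma gives
$$\eta(\mathrm{div}\,s')\,W_d(s)=u'(s,s')\,\eta(\mathrm{div}\,s)\,W_{d'}(s'),\tag{6.1}$$
with $u'$ positive and locally constant.

Call a divisor, or a section defining it, *active* if there is no neighborhood of it on which $\eta$ vanishes almost everywhere. By Lemma 4.7, $2x$ is active for every closed point $x$. Sums of disjoint active divisors are active. So there are active sections of arbitrarily large degree whose zeros avoid any given finite set.

Let $s'$ be active, with no common zeros with $s$. Pair (6.1) with a test density near $s'$ which is not orthogonal to $\eta$. We find that the germ of $W_d$ at $s$ is a multiple of the germ of $\eta(\mathrm{div}\,s)$. It vanishes if the germ of $W_{d'}$ at $s'$ does.

Suppose $\dim\mathcal H_0(\eta)\ge2$. Then some $f\ne0$ has zero germ at a fixed active section $s_0$. Given $s\ne0$, choose an active $s'$ whose zeros avoid those of $s_0$ and $s$. The germ vanishes at $s'$, and therefore at $s$.

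Thus each $W_d$ is supported on the zero section. So $f_d$ is constant along the fibers, and it vanishes by homogeneity. Up to a twist, every bundle occurs in some $V_d^*$. Hence $f=0$, a contradiction. ∎

## 7. Proof of Theorem 1.11

For $m\ge1$ put $L_m=L\otimes H^0(\mathbb P^1,\mathcal O(m))$. Evaluation $\mathrm{ev}:L_m\to L\otimes B$ is surjective, and bijective for $m=1$. The identification in [Ka] records the double coset of $\mathrm{ev}(u)$, for $u\in L_1$, by the divisor of $\mathrm{Nrd}\,u$. In this way $\Xi$ is a closed subset of the space of effective divisors of degree $N$ disjoint from $\mathrm{Spec}\,B$.

Normalize the measure $du$ on $L_m$ and the Haar measure on $H_L$ by the reduced trace form. The volume of $H_L$ is independent of $L$, since so are the residue field, ramification index and discriminant of the maximal order.

**Lemma 7.1.** *The pushforward of $du$ under $u\mapsto a=\mathrm{Nrd}(\xi-u)$ does not depend on $L$.*

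*Proof.* We may restrict to a dense Zariski open set of $a$ over which the map is smooth and the spectral curve $\Sigma_a$ is smooth. Over $\overline F$, the fiber is a $G$-torsor over the complement of the theta divisor in a component of $\mathbf{Pic}_{\Sigma_a}$ [Be, Théorème 1.4].

Dividing $du/da$ by the invariant form on $G$ gives a nowhere vanishing form on this complement. The theta divisor is irreducible or empty, so this form is translation-invariant. Its absolute value is independent of $L$, because all $L$ become isomorphic over $\overline F$, compatibly with the trace forms.

Every $L^*$-bundle on $\mathbb P^1$ is $L\otimes\mathcal O(j)$, as its Harder–Narasimhan filtration is $L$-stable. So the $F$-points of the fiber modulo $H_L$ are all the $[L]$-twisted line bundles on $\Sigma_a$ of one fixed degree. They form a torsor under $\mathrm{Pic}^0(\Sigma_a)$ if $[L]$ vanishes on $\Sigma_a$, and there are none otherwise. This condition is independent of $L$, since every $[L]$ generates $\mathrm{Br}(F)[N]$. ∎

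**7.2. Smooth measures.** Let $\phi$ be a test function on the effective divisors of degree $Nm$ disjoint from $\mathrm{Spec}\,B$. Let $f_\phi^L$ be the pushforward to $G_L$ of the measure
$$\phi(\mathrm{div}\,\mathrm{Nrd}\,u)\,\big|\mathrm{Nm}_{B/F}\mathrm{Nrd}\,\mathrm{ev}(u)\big|^{-N(m+1)/2}\,du/d^*c$$
on $(L_m\setminus0)/F^*$, where $d^*c$ is a fixed Haar measure on $F^*$. It is smooth, compactly supported and bi-$H_L$-invariant.

Let $\mathrm{ch}$ denote pushforward from $G_L$ to reduced characteristic polynomials modulo scaling by $F^*$. By Lemma 7.1, $\mathrm{ch}(f_\phi^L)$ is independent of $L$.

For $m=1$, the $f_\phi^L$ exhaust the smooth compactly supported bi-invariant measures. By the same lemma, their images on $\Xi$ are independent of $L$. So these measures form one and the same space $\mathcal S$ of measures on $\Xi$ for all $L$, and the map $\mathrm{ch}$ on $\mathcal S$ is independent of $L$.

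This map is injective. Suppose $\mathrm{ch}(f)=0$. Characters are locally integrable functions [HC], and on the regular set they depend only on the characteristic polynomial. So $\mathrm{Tr}\,\pi(f)=0$ for every irreducible $\pi$. By commutativity of the bi-invariant convolution algebra, $\pi^{H_L}$ has dimension at most $1$. Hence $\pi(f)=0$ for all $\pi$, and $f=0$.

We conclude that $f_\phi^L\in\mathcal S$ is independent of $L$ for every $m$.

**7.3. End of the proof.** If $N\nmid\deg A$, then $\mu_A^L=0$. Let $A$ be reduced of degree $Nm$. The modifications of the trivial bundle are the $u\in L_m$ with $\mathrm{div}\,\mathrm{Nrd}\,u=A$, modulo $L^*$.

Over $\overline F$, the variety of such $u$ modulo $\mathrm{GL}(N)$ is the open subset of $(\mathbb P^{N-1})^{Nm}$ where $H^0(\mathcal O(m-1))^N$ maps isomorphically to the sum of the $Nm$ quotient lines. Its complement is a divisor of multidegree $(1,\dots,1)$. The components of this divisor have independent classes, so invertible functions on the variety are constant.

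The Hecke measure and the fiber measure from 7.2 both come from nowhere vanishing sections of the square of its canonical bundle. They therefore differ by a positive factor $c(A)$. This factor can be computed over $\overline F$, so it is independent of $L$. Thus
$$f_\phi^L=\mathrm{vol}(H_L)\int\phi(A)\,c(A)\,\mu_A^L\,dA.$$
The fiber measures depend continuously on the reduced divisor $A$. So 7.2 proves (2).

If $A$ is a closed point of degree $N$, then $\mu_A^L$ is a positive multiple of the Dirac measure $\delta_A$ on $\Xi$. For two distinct such points, $\mu_A^L*\mu_{A'}^L=\mu_{A+A'}^L$. By (2), $\delta_A*\delta_{A'}$ is independent of $L$. Such pairs are dense in $\Xi\times\Xi$, and $\delta_A*\delta_{A'}$ is weakly continuous in the pair. Integrating over $\Xi\times\Xi$ gives (1). ∎
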